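\documentclass[11pt]{amsart}

\usepackage{amssymb,amsmath,amsfonts,amsthm}

\newcommand{\Cc}{\mathbb{C}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\Rr}{\mathbb{R}}
\newcommand{\Qq}{\mathbb{Q}}
\newcommand{\Zz}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\sll}{\mathfrak{sl}}
\newcommand{\su}{\mathfrak{su}}
\newcommand{\defi}[1]{\emph{#1}}
\renewcommand{\epsilon}{\varepsilon}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}

\newtheorem*{theorem*}{Theorem}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{theoremC}{Theorem C}
\newtheorem*{theoremD}{Theorem D}
\newtheorem{lemma}{Lemma}

\begin{document}

\title{Non reality and non homeomorphic conjugates of Fano manifolds}
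\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Does every deformation class of Fano manifolds contain a real variety?
Are Galois conjugate Fano manifolds homeomorphic? One construction shows
that both answers are no, even up to homotopy equivalence. It gives the same
answers for Calabi--Yau manifolds. A variant gives rigid Fano manifolds
whose field of moduli is any quadratic field of odd discriminant.
\end{abstract}

\maketitle

\section{Introduction}

A \defi{Fano manifold} is a connected smooth complex projective variety with
ample anticanonical bundle. A complex variety is \defi{real} if it can be
defined over $\Rr$. Two compact complex manifolds are \defi{deformation
equivalent} if they are joined by a chain of smooth proper families over
connected bases. Topological notions always refer to the space of complex
points.

In dimension at most three every Fano manifold can be deformed to a real one.
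This follows from the classification: a general member of each family is the
zero locus of a section of a vector bundle, where the ambient space and the
bundle are defined over $\Qq$ (see \cite{DFT} for threefolds), and one may take
the section to be rational. The same argument applies to the usual examples in
higher dimension, such as complete intersections in flag varieties.

Whether every deformation class of complex varieties has a real member is a
basic question of real algebraic geometry. V.~Kharlamov and V.~Kulikov
\cite{KK} found counterexamples among rigid surfaces of general type. For Fano
manifolds the question was, to our knowledge, open. We settle it in a strong
form.

\begin{theoremA}
There is a Fano manifold that is not homotopy equivalent to any real projective
variety. In particular its deformation class has no real member.
\end{theoremA}

\section{}

The second question concerns all of $\Aut\Cc$. For $\sigma\in\Aut\Cc$, the
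\defi{conjugate} $X^\sigma$ of $X$ is obtained by applying $\sigma$ to the
coefficients of equations of $X$. J.-P.~Serre \cite{Se} discovered that $X$ and
$X^\sigma$ can have different fundamental groups. H.~Abelson \cite{Ab} gave non
homeomorphic conjugates with finite fundamental group, and F.~Charles \cite{Ch}
gave conjugates with different real cohomology algebras. D.~Reed \cite{Re} asked
for simply connected examples. They were found by S.~Schreieder \cite{Sc}, who
also obtained examples in every birational class of dimension at least $10$.
The varieties of \cite{Ch,Sc} are built by blowing up graphs of morphisms, and
they are distinguished by their cohomology rings. Can the conjugates of a Fano
manifold have different topological types?

\begin{theoremB}
For every $r$ there are $2^r$ conjugate Fano manifolds, no two of which are
homotopy equivalent. They are rational, and their integral cohomology rings are
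isomorphic.
\end{theoremB}

We shall determine exactly which conjugates of our examples are homotopy
equivalent, and which are deformation equivalent. The analogues of theorems A
and B for Calabi--Yau manifolds follow (theorem D, in section \ref{sec:cy}).

The dimensions of these examples are large, and our proof gives no explicit
bound for them. If one only considers deformations through Fano manifolds, there
are explicit examples.

\begin{theoremC}
Let $K$ be a quadratic field of odd discriminant. There is a Fano manifold $V$
of Picard number $2$, with $H^1(V,T_V)=0$, such that $V^\sigma\cong V$ if
$\sigma$ fixes $K$ pointwise, and such that otherwise $V$ and $V^\sigma$ cannot
be joined by families of Fano manifolds.
\end{theoremC}

So the absolute Galois group of $\Qq$ acts non trivially on the set of families
of Fano manifolds. On the components of the moduli space of surfaces of general
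type its action is known to be faithful \cite{EV,BCG}. We do not prove
faithfulness for Fano manifolds: all the fields that occur here are composita of
quadratic fields.

\section{}

Here is the idea. For an odd prime $p$, the trace form on $\sll_p$ has two
families of maximal isotropic subspaces. They are conjugate over
$\Qq(\sqrt{\pm p})$, and no isometry commuting with $\mathrm{GL}_p$ exchanges
them. This remains true if $\mathrm{GL}_p$ is replaced by a certain finite
$p$-group $P$. We use the two families to build two flag bundles over a large
Grassmannian. The Grassmannian makes the total spaces Fano, and it receives maps
from high skeleta of $BP$. By a theorem of W.~Dwyer and A.~Zabrodsky \cite{DZ},
these maps detect the family, provided that enough classes in $H^2$ are kept
fixed. Finally we add projective bundles, until every homotopy equivalence is
forced to fix these classes up to one common sign.

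Some of the ingredients are classical. Homomorphisms to $\mathrm{SO}(2m)$ that
are conjugate in $\mathrm{O}(2m)$ but not in $\mathrm{SO}(2m)$ appear in the
study of element-conjugacy \cite{La}. Testing maps between classifying spaces on
$p$-subgroups is the method of \cite{DZ,JMO}. The idea of modifying a variety so
that its cohomology ring remembers extra data comes from C.~Voisin \cite{Vo},
and it is also used in \cite{Ch,Sc}. These authors use blow-ups. We use
projective bundles, in order to keep the anticanonical bundle ample.

\section{Isotropic flags}
\label{sec:flags}

Let $k\ge3$ be odd, and put
$$m=\frac{k^2-1}{2}\ge4,\qquad k^*=(-1)^{(k-1)/2}k,\qquad
\chi_k(\sigma)=\frac{\sigma(\sqrt{k^*})}{\sqrt{k^*}}\in\{\pm1\}.$$
The form $\tr(xy)$ on $\sll_k(\Cc)$ is non degenerate of rank $2m$, and it is
definite on the real form $\su(k)$. Fix an orientation of $\su(k)$. If $U$ is a
maximal isotropic subspace, taking the real part with respect to $\su(k)$ gives
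an $\Rr$-linear isomorphism $U\to\su(k)$. The \defi{sign} of $U$ is $+1$ if this
isomorphism preserves the orientation, and $-1$ otherwise. The two signs
correspond to the two families of maximal isotropic subspaces. An isometry
multiplies the sign by its determinant.

Let $B=\Gr(k,n)$ with $n\ge k+2$, let $S$ be the tautological subbundle, and let
$h=c_1(S^*)$. Let $W=\sll(S)$ be the bundle of traceless endomorphisms of $S$.
Since $\mathrm{GL}_k$ is connected, signs make sense in the fibres of $W$. For
$\delta=\pm1$ let
$$F^\delta=F^\delta_{k,n}\longrightarrow B$$
be the bundle of isotropic flags $U_1\subset\dots\subset U_m\subset W$, where
$\dim U_i=i$ and $U_m$ has sign $\delta$. Its fibre is the full flag variety of
$\mathrm{Spin}(2m)$. Put $x_i=-c_1(U_i/U_{i-1})$, and consider the fundamental
weights
\begin{gather*}
\omega_i=x_1+\dots+x_i\qquad(i\le m-2),\\
\omega_{m-1}=\tfrac12(x_1+\dots+x_{m-1}-x_m),\qquad
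\omega_m=\tfrac12(x_1+\dots+x_m).
\end{gather*}

The fundamental group of $\mathrm{PGL}_k$ has odd order, so the adjoint
representation lifts to $\mathrm{Spin}(2m)$. Hence each $\omega_i$ is the class
of a line bundle. This line bundle is a quotient of the pull-back of the bundle
on $B$ associated with a representation of $\mathrm{GL}_k$ that does not depend
on $n$. After twisting by a power of the determinant, these representations give
sums of Schur functors of $S^*$, which are globally generated. So there is an
integer $a\ge0$, depending only on $k$, such that the classes
$$\ell_i=\omega_i+ah$$
are globally generated. The classes $h,\ell_1,\dots,\ell_m$ form a basis of
$\Pic F^\delta=H^2(F^\delta,\Zz)$. Their sum is ample, and
\begin{equation}
\label{eq:c1F}
c_1(F^\delta)=nh+2\sum\omega_i=(n-2ma)h+2\sum\ell_i .
\end{equation}
We use the same names for the classes on $F^+$ and on $F^-$.

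\begin{lemma}
\label{lem:basic}
\textup{(i)} For $\sigma\in\Aut\Cc$ there is an isomorphism
$(F^\delta)^\sigma\cong F^{\delta\chi_k(\sigma)}$ that matches the line bundles
of classes $h,\ell_1,\dots,\ell_m$.

\textup{(ii)} The map $\Sym^2H^2(F^\delta,\Qq)\to H^4(F^\delta,\Qq)$ is
injective.
\end{lemma}

\begin{proof}
(i) For a rational quadratic form of rank $2m$ and determinant $\Delta$, the
automorphism $\sigma$ exchanges the two families exactly when it changes the
sign of $\sqrt{(-1)^m\Delta}$. The space $\sll_k(\Qq)$ is the orthogonal sum of
$k(k-1)/2$ hyperbolic planes and of the space of traceless diagonal matrices.
The latter has dimension $k-1$ and determinant $k$. Thus $(-1)^m\Delta=k^*$
modulo squares.

The scheme $F^+\sqcup F^-$ of all isotropic flags is defined over $\Qq$, and so
are the bundles $S$ and $U_i$. The fibre over a rational point of $B$ shows that
$\sigma$ permutes the two components through $\chi_k(\sigma)$. The line bundles
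correspond because their squares do and the Picard group has no torsion.

(ii) By the Borel presentation, $H^*(F^\delta,\Qq)$ is generated over
$H^*(B,\Qq)$ by the $x_i$. The relations express the Pontryagin classes and the
Euler class of $\su(S)$ in terms of the $x_i$. As $m\ge4$, the only relation in
degree $4$ is
$$\sum x_i^2=\mathrm{ch}_2(W)=(k-1)h^2-2k\,c_2(S).$$
Since $h^2$ and $c_2(S)$ form a basis of $H^4(B,\Qq)$, this relation only serves
to eliminate $c_2(S)$.
\end{proof}

We now recall the result from homotopy theory that we need.

\begin{theorem*}[\cite{DZ}]
Let $P$ be a finite $p$-group and let $G$ be a compact Lie group. Then
$\rho\mapsto B\rho$ is a bijection from the set of conjugacy classes of
homomorphisms $P\to G$ to the set of homotopy classes $[BP,BG]$.
\end{theorem*}

We shall use it on skeleta. Fix a CW structure on $BP$ with finite skeleta
$BP^j$.

\begin{lemma}
\label{lem:skel}
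Let $P$ be a finite $p$-group and let $G$ be a compact connected Lie group.

\textup{(i)} For $j$ large, two homomorphisms $P\to G$ whose associated
principal bundles are isomorphic over $BP^j$ are conjugate.

\textup{(ii)} For every $j$ there is $j'\ge j$ such that the restriction to
$BP^j$ of any principal $G$-bundle on $BP^{j'}$ is associated with a
homomorphism $P\to G$.
\end{lemma}

\begin{proof}
Let $BG_t$ be the $t$-th Postnikov section of $BG$, and let $I_t=[BP,BG_t]$. The
space $BG$ is simply connected with finitely generated homotopy groups. The
cohomology of $P$ with finitely generated coefficients is finite in positive
degrees. By induction on $t$, the set $I_t$ is therefore finite, and so are the
fundamental groups of the components of $\mathrm{Map}(BP,BG_t)$. The
$\varprojlim^1$ terms in the Milnor sequence vanish, and
$[BP,BG]=\varprojlim I_t$. By obstruction theory we also have
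$$I_t=[BP^{t+1},BG_t],\qquad [BP^t,BG]=[BP^t,BG_t].$$

There are finitely many conjugacy classes of homomorphisms $P\to G$. By the
theorem they inject into $\varprojlim I_t$, hence into some $I_t$. This gives
(i) for $j\ge t+1$.

Since the sets $I_t$ are finite, for each $j$ there is $t\ge j$ such that $I_t$
and the inverse limit have the same image in $I_j$. By the theorem, every
element of this image comes from a homomorphism. This gives (ii) with $j'=t+1$.
\end{proof}

\begin{lemma}
\label{lem:key}
Let $p$ be an odd prime and let $n$ be large enough. Suppose that
$\varphi:F^\delta_{p,n}\to F^{\delta'}_{p,n}$ is a continuous map with
$\varphi^*h=h$ and $\varphi^*\ell_i=\ell_i$ for all $i$. Then $\delta=\delta'$.
\end{lemma}

\begin{proof}
Let $\zeta=e^{2\pi i/p}$. Let $P\subset\mathrm{U}(p)$ be generated by the cyclic
permutation matrix $\alpha$, the matrix
$\beta=\diag(1,\zeta,\dots,\zeta^{p-1})$, and the group $C$ of scalar matrices
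of order dividing $p^2$. It is a $p$-group with centre $C$, and
$P/C\cong(\Zz/p)^2$. Let $\rho:P\to\mathrm{U}(p)$ be the inclusion.

The matrices $\alpha^u\beta^v$, with $(u,v)\ne(0,0)$ modulo $p$, form a basis of
$\sll_p$. They are eigenvectors of $\Ad\rho$, and each non trivial character of
$P/C$ occurs exactly once. The trace form pairs the eigenline of a character
with that of its inverse. Choosing one character in each of the $m$ pairs, and
ordering them, we obtain a $P$-invariant isotropic flag. Replacing one character
by its inverse changes the sign of the flag, so we may assume that this sign is
$\delta$.

Take $j\ge3$ as in lemma \ref{lem:skel}(i) for $G=\mathrm{SO}(2m)$. Then take
$j'$ as in lemma \ref{lem:skel}(ii) for $G=\mathrm{U}(p)$, and suppose that
$n\ge p+j'$. The vector bundle on $BP^{j'}$ associated with $\rho$ is a
pull-back of $S$. The invariant flag lifts its classifying map to a map
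$s:BP^{j'}\to F^\delta$. Write $E,E_i$ for the pull-backs of $S,U_i$ by $s$, and
$E',E'_i$ for their pull-backs by $\varphi\circ s$. Over $BP^j$ the bundle $E'$
is associated with a homomorphism $\rho':P\to\mathrm{U}(p)$.

We have $\varphi^*h=h$ and
$\Hom(P,\mathrm{U}(1))=H^2(BP,\Zz)=H^2(BP^j,\Zz)$. Hence
\begin{equation}
\label{eq:det}
\det\rho'=\det\rho .
\end{equation}
We also have $\varphi^*x_i=x_i$, so the line bundles $E_i/E_{i-1}$ and
$E'_i/E'_{i-1}$ are isomorphic. Hence $E_m\cong E'_m$ as topological complex
vector bundles. By the definition of the sign, this gives an isomorphism of real
vector bundles $\su(E)\cong\su(E')$ that multiplies the orientation by
$\delta\delta'$. By the choice of $j$, there is an isometry $g$ of $\su(p)$ such
that
\begin{equation}
\label{eq:g}
\Ad\rho'=g\,(\Ad\rho)\,g^{-1},\qquad\det g=\delta\delta'.
\end{equation}

In particular $\Ad\rho'$ has no non zero invariant vector, so $\rho'$ is
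irreducible. Thus $\rho'(z)=z^b$ for $z\in C$, for some integer $b$. By
\eqref{eq:det} we have $z^{bp}=z^p$, that is $b\equiv1\pmod p$. Let
$\rho''=\rho'\otimes(\det\rho)^{(1-b)/p}$. It agrees with $\rho$ on $C$. Every
$\gamma\in P\setminus C$ is conjugate to $\zeta\gamma$, so the characters of
$\rho$ and $\rho''$ vanish outside $C$. Therefore $\rho''$ and $\rho$ are
conjugate in $\mathrm{U}(p)$. As $\Ad\rho''=\Ad\rho'$, the homomorphisms
$\Ad\rho'$ and $\Ad\rho$ are conjugate by an isometry of determinant $1$.

Together with \eqref{eq:g}, this yields an isometry of determinant
$\delta\delta'$ that commutes with $\Ad\rho$. It preserves every eigenline, and
it acts by inverse scalars on two paired eigenlines. So its determinant is $1$.
\end{proof}

\section{Non reality}
\label{sec:real}

Fix a finite non empty set $\Sigma$ of odd primes. Put
$K=\Qq(\sqrt{p^*}:p\in\Sigma)$ and $\chi=(\chi_p)_{p\in\Sigma}$. The character
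$\chi$ identifies $\mathrm{Gal}(K/\Qq)$ with $\{\pm1\}^\Sigma$. We write
$\kappa$ for complex conjugation. For $\delta\in\{\pm1\}^\Sigma$ let
$$X_0=\prod_{p\in\Sigma}F^{\delta_p}_{p,n}.$$
List the classes $h$ and $\ell_i$ of all the factors as $e_0,e_1,\dots,e_r$,
where $e_0$ is one of the classes $h$ and the order does not depend on $\delta$.
They form a basis of $H^2(X_0,\Zz)$, and $r\ge4$. Let $L_j$ be the line bundle
of class $e_j$.

Write $c_1(X_0)=\sum b_je_j$. By \eqref{eq:c1F} we can choose $n$ so large that
$b_0>r$, that $b_j\ge2$ for all $j$, and that lemma \ref{lem:key} holds for
every $p\in\Sigma$. Define a tower of projective bundles of rank one quotients
$$X_j=\Pp\big(\OO^{\oplus N_j}\oplus L_0\oplus L_j\big)\longrightarrow X_{j-1},
\qquad N_j=\dim X_{j-1},\qquad 1\le j\le r.$$
Let $u_j=c_1(\OO_{X_j}(1))$ and $X^\delta=X_r$. Then
$$c_1(X^\delta)=(b_0-r)e_0+\sum_{j=1}^r(b_j-1)e_j+\sum_{j=1}^r(N_j+2)u_j.$$
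All the coefficients are positive. All the classes $e_j$ and $u_j$ are globally
generated, and every curve has positive degree on one of them. So the
anticanonical bundle is globally generated and ample, and $X^\delta$ is a Fano
manifold. It is rational, since it is a tower of Zariski locally trivial bundles
with rational fibres. By lemma \ref{lem:basic}(i),
\begin{equation}
\label{eq:conj}
(X^\delta)^\sigma\cong X^{\delta\chi(\sigma)}.
\end{equation}
In particular, complex conjugation of points is a homeomorphism
$X^\delta\to X^{\delta\chi(\kappa)}$. It changes the signs of all the classes
$e_j$ and $u_j$.

\begin{theoremA}
If $\Sigma$ contains a prime $p\equiv3\pmod4$, then $X^\delta$ is not homotopy
equivalent to any real projective variety, smooth or not.
\end{theoremA}

Let $A^\delta\subset H^*(X^\delta,\Qq)$ be the subalgebra generated by $H^2$.

\begin{lemma}
\label{lem:rigid}
Let $\theta:A^{\delta'}\to A^\delta$ be an isomorphism of graded algebras that
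maps $H^2(X^{\delta'},\Zz)$ onto $H^2(X^\delta,\Zz)$. There is $\epsilon=\pm1$
such that $\theta(e_j)=\epsilon e_j$ and $\theta(u_j)=\epsilon u_j$ for all $j$.
\end{lemma}

\begin{proof}
We first claim that
$$H^2(X_j,\Zz)=\{v\in H^2(X^\delta,\Zz): v^{1+\dim X_j}=0\}.$$
One inclusion is clear. For the other, suppose that $v$ involves some $u_i$ with
$i>j$. A fibre of $X^\delta\to X_0$ is a product of projective spaces, and $v$
is non zero on the factor $\Pp^{N_i+1}$. So $v^{N_i+1}\ne0$, and
$N_i\ge\dim X_j$. This proves the claim.

Hence $\theta$ respects the lattices $H^2(X_j,\Zz)$ and the subalgebras $A_j$
that they generate. The projective bundle formula gives
\begin{equation}
\label{eq:pb}
A_j=A_{j-1}[u_j]\big/\big(u_j^{N_j}(u_j-e_0)(u_j-e_j)\big).
\end{equation}
By \eqref{eq:pb} and lemma \ref{lem:basic}(ii), there is no quadratic relation
among the classes of degree $2$.

Fix $j\ge1$. Write $\theta(u_j)=\epsilon_ju_j+y$, with $\epsilon_j=\pm1$ and
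$y\in H^2(X_{j-1},\Zz)$, and put $v=\theta(e_0)$ and $w=\theta(e_j)$. Apply
$\theta$ to the relation in \eqref{eq:pb}. Up to sign, we get a monic polynomial
of degree $N_j+2$ over $A_{j-1}$ that vanishes at $u_j$. Its roots are
$-\epsilon_jy$, repeated $N_j$ times, $\epsilon_j(v-y)$ and $\epsilon_j(w-y)$.
It must be equal to the polynomial in \eqref{eq:pb}. Comparing the first two
power sums of the roots, we find
\begin{align}
\epsilon_j\big(v+w-(N_j+2)y\big)&=e_0+e_j,\label{eq:p1}\\
N_jy^2+(v-y)^2+(w-y)^2&=e_0^2+e_j^2.\label{eq:p2}
\end{align}

As there is no quadratic relation, \eqref{eq:p2} is an identity between
quadratic forms on $H_2(X^\delta,\Zz)$. Evaluate it on the basis dual to
$e_0,\dots,e_r,u_1,\dots,u_r$. The right hand side only takes the values $0$ and
$1$. Since $N_j\ge2$, we get $y=0$. Since $v$ and $w$ are non zero, they are
then equal to $\pm e_0$ and $\pm e_j$, in some order. Now \eqref{eq:p1} gives
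$$\{\theta(e_0),\theta(e_j)\}=\{\epsilon_je_0,\epsilon_je_j\}.$$
This holds for every $j$, and $r\ge2$. Therefore $\theta(e_0)=\pm e_0$. It
follows that $\theta(e_0)=\epsilon_je_0$ and $\theta(e_j)=\epsilon_je_j$ for
every $j$, so all the $\epsilon_j$ are equal.
\end{proof}

\begin{lemma}
\label{lem:sign}
Let $f:X^\delta\to X^{\delta'}$ be a continuous map, and let $\epsilon=\pm1$ be
such that $f^*e_j=\epsilon e_j$ for all $j$. If $\epsilon=1$ then
$\delta'=\delta$. If $\epsilon=-1$ then $\delta'=\delta\chi(\kappa)$.
\end{lemma}

\begin{proof}
Composing with complex conjugation reduces the second case to the first. So let
$\epsilon=1$ and $p\in\Sigma$. The projection $X^\delta\to F^{\delta_p}_{p,n}$
has a section. Compose this section with $f$, and then with the projection to
$F^{\delta'_p}_{p,n}$. The resulting map preserves $h$ and the $\ell_i$. By
lemma \ref{lem:key} we have $\delta_p=\delta'_p$.
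\end{proof}

\section{}

Let us prove theorem A. Suppose that $X^\delta$ is homotopy equivalent to a real
projective variety $Z$. Then $Z$ has positive dimension, so the class of a real
ample line bundle is non zero in $H^2(Z,\Qq)$. Complex conjugation on $Z$ sends
this class to its opposite. We thus obtain a homotopy equivalence
$f:X^\delta\to X^\delta$ such that $f^*$ has the eigenvalue $-1$ on $H^2$. By
lemma \ref{lem:rigid}, $f^*=-1$ on the whole of $H^2$. Lemma \ref{lem:sign} then
gives $\chi(\kappa)=1$. But $\chi_p(\kappa)=-1$ when $p\equiv3\pmod4$, which is
a contradiction.

We have only used the existence of a self-equivalence reversing a non zero class
of degree $2$. Applied to $c_1$, the argument shows that no complex manifold
deformation equivalent to $X^\delta$ has an antiholomorphic automorphism.
Likewise, no symplectic form on $X^\delta$ is reversed by a diffeomorphism.

\section{Non homeomorphic conjugates}

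We keep the notation of section \ref{sec:real}, and we put $X=X^\delta$.

\begin{theoremB}
Let $\sigma\in\Aut\Cc$.
\begin{enumerate}
\item $X^\sigma$ is homotopy equivalent to $X$ if and only if $\sigma$ acts on
$K$ as the identity or as complex conjugation.
\item $X^\sigma$ is deformation equivalent to $X$ if and only if $\sigma$ acts
on $K$ as the identity.
\item The graded rings $H^*(X^\sigma,\Zz)$ and $H^*(X,\Zz)$ are isomorphic.
\end{enumerate}
\end{theoremB}

If all the primes of $\Sigma$ are congruent to $1$ modulo $4$, then $K$ is real,
and the conjugates of $X$ have $2^{\#\Sigma}$ different homotopy types. This is
the statement of the introduction. The last assertion rests on the following
lemma.

\begin{lemma}
\label{lem:ring}
There is an isomorphism of graded rings $H^*(F^-,\Zz)\to H^*(F^+,\Zz)$ that
preserves $h$ and the $\ell_i$.
\end{lemma}

\begin{proof}
Let $\widehat B\to B$ be the bundle of complete flags in $S$, and let
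$\widehat F^\delta=F^\delta\times_B\widehat B$. Over $\widehat B$ the bundle $S$
is topologically a sum of line bundles. So $\diag(1,-1,0,\dots,0)$ is a
continuous section of $W$ that is nowhere isotropic. The reflection in this
section has determinant $-1$. It induces a homeomorphism
$\widehat F^+\to\widehat F^-$ over $\widehat B$ that preserves the $x_i$.

The group $H^*(\widehat F^\delta,\Zz)$ has no torsion, and $H^*(F^\delta,\Zz)$
is a direct summand of it. This summand consists of the integral classes in the
$\Qq$-algebra generated by $H^*(B)$ and the $x_i$. The homeomorphism therefore
identifies the two summands.
\end{proof}

\section{}

Let us prove theorem B. By \eqref{eq:conj} we have $X^\sigma\cong X^{\delta'}$
with $\delta'=\delta\chi(\sigma)$. If $\chi(\sigma)=1$, the two varieties are
isomorphic. If $\chi(\sigma)=\chi(\kappa)$, they are homeomorphic by complex
conjugation.

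Conversely, let $f:X^\delta\to X^{\delta'}$ be a homotopy equivalence. Lemma
\ref{lem:rigid} attaches a sign $\epsilon$ to $f^*$. By lemma \ref{lem:sign},
$\chi(\sigma)=1$ if $\epsilon=1$, and $\chi(\sigma)=\chi(\kappa)$ if
$\epsilon=-1$. This proves (1).

A deformation equivalence gives a diffeomorphism that preserves $c_1$. The class
$c_1$ is non zero, and its expression in the classes $e_j,u_j$ does not depend
on $\delta$. So $\epsilon=1$, which proves (2).

Finally, (3) follows from lemma \ref{lem:ring}, the K\"unneth formula and the
projective bundle formula.

\section{Rigid examples}

Let $K$ be a quadratic field of odd discriminant $d$. Take $k=|d|$ if $d\ne-3$,
and $k=27$ if $d=-3$. Then $k\ge5$ and $K=\Qq(\sqrt{k^*})$. With the notation of
section \ref{sec:flags}, let $\pi:V^\delta\to B=\Gr(k,n)$ be the bundle of
maximal isotropic subspaces $U\subset W$ of sign $\delta$. Its fibre is a spinor
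variety, so it has Picard number $2$. As in lemma \ref{lem:basic}(i), we have
$(V^\delta)^\sigma\cong V^{\delta\chi_k(\sigma)}$.

\begin{theoremC}
If $n>(m-1)(k-1)$, then $V^+$ and $V^-$ are Fano manifolds with $H^1(T)=0$. They
are not isomorphic, and they cannot be joined by families of Fano manifolds.
\end{theoremC}

For instance $(k,n)=(5,45)$ gives $K=\Qq(\sqrt5)$ in dimension $266$. The choice
$(k,n)=(7,139)$ gives $K=\Qq(\sqrt{-7})$, hence a family of Fano manifolds with
no real member, in dimension $1200$.

\begin{proof}
The relative tangent bundle of $\pi$ is $\Lambda^2U^*$, so
$c_1(V^\delta)=nh+(m-1)c_1(U^*)$. The line bundle $\det U^*$ is a quotient of
$\pi^*\Lambda^mW$. All the coordinates of the weights of $\Lambda^m\sll_k$ are
at least $-(k-1)$. Hence $\Lambda^mW\otimes(\det S^*)^{k-1}$ is a sum of Schur
functors of $S^*$, and the $\pi$-ample class $c_1(U^*)+(k-1)h$ is globally
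generated. The bound on $n$ now shows that $V^\delta$ is Fano.

We next use Bott's theorem \cite{Bo}. It gives $R\pi_*\OO=\OO$ and
$R\pi_*T_{V^\delta/B}=\Lambda^2W$. It also shows that a bundle on $B$ associated
with $S$ and a representation of $\mathrm{GL}_k$ has cohomology only in degrees
divisible by $n-k$. So $H^1(B,\Lambda^2W)=0$. The irreducible summands of
$\Lambda^2\sll_k$ are non trivial, and the coordinates of their highest weights
have sum zero. Each of these weights therefore has a negative coordinate, and
$H^0(B,\Lambda^2W)=0$. Since $H^0(T_B)=\sll_n$ and $H^1(T_B)=0$, we conclude
that $H^1(T_{V^\delta})=0$ and that the identity component of $\Aut V^\delta$ is
$\mathrm{PGL}_n$.

Suppose that $\varphi:V^+\to V^-$ is an isomorphism. It induces an automorphism
of $\mathrm{PGL}_n$. After composing $\varphi$ with an element of
$\mathrm{PGL}_n$, we may assume that this automorphism is the identity or the
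inverse transpose. Accordingly, $\pi\circ\varphi$ gives an equivariant map from
$V^+$ to $\Gr(k,n)$ or to $\Gr(n-k,n)$.

Let $S_0\subset\Cc^n$ be a point of $B$. The subgroup of $\mathrm{GL}_n$ that
fixes $S_0$ pointwise acts trivially on the fibre of $V^+$ over $S_0$. It is
transitive on $\Cc^n\setminus S_0$, so all its proper invariant subspaces lie in
$S_0$. As $n>2k$, the second case is impossible, and in the first case
$\pi\circ\varphi=\pi$. Thus $\varphi$ induces a $\mathrm{GL}_k$-equivariant
isomorphism between the two spinor varieties of $\sll_k$.

For $m\ge5$ the automorphism group of the spinor variety is $\mathrm{PSO}(2m)$
\cite{De}. So our isomorphism is induced by an isometry $g$ of $\sll_k$ with
$\det g=-1$, and $g$ commutes with $\Ad\mathrm{GL}_k$ up to sign. The sign is
$+1$ because $\mathrm{GL}_k$ is connected. Schur's lemma gives $g=\pm1$, whose
determinant is $1$. This contradiction shows that $V^+\not\cong V^-$.

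Finally, $H^2(T)=0$ for every Fano manifold, by Nakano vanishing. The moduli
stack of Fano manifolds is therefore smooth, and its connected components are
irreducible. The manifolds $V^+$ and $V^-$ are two distinct open points of this
stack, so they lie in different components.
\end{proof}

\section{Calabi--Yau manifolds}
\label{sec:cy}

We return to $X=X^\delta$ and to the field $K$ of section \ref{sec:real}. Let
$D=\dim X$ and $c=c_1(X)$. Choose $M\ge D+4$ such that $2c$ is not divisible by
$M(M+1)$ in $H^2(X,\Zz)$. Let $Y\subset X\times\Pp^M$ be a smooth anticanonical
divisor, which exists by Bertini's theorem. Then $Y$ is simply connected, its
canonical bundle is trivial, and $H^i(Y,\OO)=0$ for $0<i<\dim Y$.

\begin{theoremD}
The conjugate $Y^\sigma$ is homotopy equivalent to $Y$ if and only if $\sigma$
acts on $K$ as the identity or as complex conjugation. If $K$ is not real, then
$Y$ is not homotopy equivalent to any real projective variety.
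\end{theoremD}

\begin{proof}
The variety $Y^\sigma$ is a smooth anticanonical divisor in
$X^{\delta'}\times\Pp^M$, where $\delta'=\delta\chi(\sigma)$. Smooth members of
a linear system are diffeomorphic, so the condition on $\sigma$ is sufficient.

We have $\dim Y\ge2D+3$. By the Lefschetz theorem the inclusion
$Y\subset X\times\Pp^M$ is $(2D+3)$-connected. In particular it induces
isomorphisms on cohomology up to degree $2D+2$. Hence
$H^2(Y,\Zz)=H^2(X,\Zz)\oplus\Zz t$, where $t$ is the hyperplane class of
$\Pp^M$. The first summand is the set of classes $v$ with $v^{D+1}=0$, and it
generates a copy of $A^\delta$. Moreover the inclusion of $X\times\{\mathrm{pt}\}$
can be deformed into $Y$.

Let $f:Y\to Y^\sigma$ be a homotopy equivalence. Lemma \ref{lem:rigid} applies
to $f^*$ and gives a sign $\epsilon$. Lemma \ref{lem:sign} then applies to the
composite $X^\delta\to Y\to Y^\sigma\to X^{\delta'}$. This proves the first
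assertion.

Suppose now that $K$ is not real and that $Y$ is homotopy equivalent to a real
projective variety. As in the proof of theorem A, there is a self-equivalence
$f$ of $Y$ with the eigenvalue $-1$ on $H^2$. Its sign $\epsilon$ is $1$, by
lemma \ref{lem:sign}. So $f^*$ is the identity on $H^2(X)$, and $f^*t=-t+y$ for
some $y\in H^2(X,\Zz)$. For $x\in H^2(X,\Rr)$ and $s\in\Rr$, the integral
$\int_Y(x+st)^{\dim Y}$ is a non zero constant times
$$Q(x,s)=s^{M-1}\Big(M(M+1)\int_Xx^D+Ds\int_Xc\,x^{D-1}\Big).$$
Since $f$ has degree $\pm1$, we have $Q(x+sy,-s)=\pm Q(x,s)$. The coefficient of
$s^{M-1}$ shows that the sign is $(-1)^{M-1}$. The coefficient of $s^M$ then
gives
$$\int_X\big(M(M+1)y-2c\big)\,x^{D-1}=0\qquad\text{for all }x.$$
Differentiate at an ample class $x$ and apply the hard Lefschetz theorem. We
obtain $M(M+1)y=2c$, which contradicts the choice of $M$.
\end{proof}

\begin{thebibliography}{BCG}

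\bibitem[Ab]{Ab} H.~Abelson, \emph{Topologically distinct conjugate varieties
with finite fundamental group}, Topology 13 (1974), 161--176.

\bibitem[BCG]{BCG} I.~Bauer, F.~Catanese and F.~Grunewald, \emph{Faithful
actions of the absolute Galois group on connected components of moduli spaces},
Invent. Math. 199 (2015), 859--888.

\bibitem[Bo]{Bo} R.~Bott, \emph{Homogeneous vector bundles}, Ann. of Math. 66
(1957), 203--248.

\bibitem[Ch]{Ch} F.~Charles, \emph{Conjugate varieties with distinct real
cohomology algebras}, J. Reine Angew. Math. 630 (2009), 125--139.

\bibitem[DFT]{DFT} L.~De Biase, E.~Fatighenti and F.~Tanturri, \emph{Fano
3-folds from homogeneous vector bundles over Grassmannians}, arXiv:2009.13382.

\bibitem[De]{De} M.~Demazure, \emph{Automorphismes et d\'eformations des
vari\'et\'es de Borel}, Invent. Math. 39 (1977), 179--186.

\bibitem[DZ]{DZ} W.~Dwyer and A.~Zabrodsky, \emph{Maps between classifying
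spaces}, Algebraic Topology, Barcelona 1986, Lecture Notes in Math. 1298,
Springer, 1987, 106--119.

\bibitem[EV]{EV} R.~Easton and R.~Vakil, \emph{Absolute Galois acts faithfully
on the components of the moduli space of surfaces: a Belyi-type theorem in
higher dimension}, arXiv:0704.3231.

\bibitem[JMO]{JMO} S.~Jackowski, J.~McClure and B.~Oliver, \emph{Homotopy
classification of self-maps of $BG$ via $G$-actions, I and II}, Ann. of Math.
135 (1992), 183--270.

\bibitem[KK]{KK} V.~Kharlamov and Vik.~Kulikov, \emph{On real structures of
rigid surfaces}, Izv. Math. 66 (2002), 133--150.

\bibitem[La]{La} M.~Larsen, \emph{On the conjugacy of element-conjugate
homomorphisms}, Israel J. Math. 88 (1994), 253--277.

\bibitem[Re]{Re} D.~Reed, \emph{The topology of conjugate varieties}, Math. Ann.
305 (1996), 287--309.

\bibitem[Sc]{Sc} S.~Schreieder, \emph{Multiplicative sub-Hodge structures of
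conjugate varieties}, Forum Math. Sigma 2 (2014), e1.

\bibitem[Se]{Se} J.-P.~Serre, \emph{Exemples de vari\'et\'es projectives
conjugu\'ees non hom\'eomorphes}, C. R. Acad. Sci. Paris 258 (1964), 4194--4196.

\bibitem[Vo]{Vo} C.~Voisin, \emph{On the homotopy types of compact K\"ahler and
complex projective manifolds}, Invent. Math. 157 (2004), 329--343.

\end{thebibliography}

\end{document}
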